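\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}\newcommand{\cN}{\mathcal N}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cJ}{\mathcal J}\newcommand{\cP}{\mathcal P}\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}\newcommand{\Zan}{Z^{\mathrm{an}}}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Res}{Res}
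\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\avg}{avg}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\PGSp}{PGSp}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Cl}{Cl}

\begin{document}

\title{Ranks of elliptic curves over cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$. We prove that the average rank of $E(K)$ is bounded, as $K$ varies through all cubic fields ordered by discriminant. If $E$ has no rational point of order $2$, we show that the rank grows by at most $\frac32$ on average, and that $E(K)=E(\Q)$ for a positive proportion of $K$. These results come from a bound for the average size of a $2$-Selmer group. To prove it, we parameterize Selmer elements by Lagrangian subspaces of twisted $2\times2\times2$ cubes, and count them using effective equidistribution in $\Sp_8$.
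\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$. For each cubic field $K$, the kernel of the trace map $\Res_{K/\Q}E\to E$ is an abelian surface $A_K$, and
\[\rk E(K)=\rk E(\Q)+\rk A_K(\Q).\]
In this paper, we ask how these ranks behave as $K$ varies.

By a \emph{family} of cubic fields, we mean a non-empty set $\Sigma$ defined by conditions on $K\otimes\Q_v$ at finitely many places $v$. Write $D_K$ for the discriminant of $K$. By the theorem of Davenport and Heilbronn, the set $\Sigma(X)=\{K\in\Sigma:|D_K|\le X\}$ has size asymptotic to a positive multiple of $X$. For a function $\phi\geq0$ on $\Sigma$, we put
\[\avg_\Sigma\phi=\limsup_{X\to\infty}\frac1{\#\Sigma(X)}\sum_{K\in\Sigma(X)}\phi(K),\]
and we drop the subscript when $\Sigma$ consists of all cubic fields. All proportions are lower densities.

Lemke Oliver and Thorne \cite[\S1]{LOT} have proposed an analogue of Goldfeld's conjecture in this setting: $\rk A_K(\Q)$ should be $0$ or $1$ for almost all $K$, with both values occurring a positive proportion of the time. Two weak forms of the conjecture are that the average rank is bounded, and that the rank fails to grow for a positive proportion of $K$. We prove the first for all $E$, and the second for all $E$ with $E(\Q)[2]=0$.

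\subsection{Mordell--Weil ranks}

\begin{theorem}\label{thm:rank}
Let $E$ be an elliptic curve over $\Q$.
\begin{enumerate}
\item The average rank of $E(K)$ over cubic fields $K$ is bounded.
\item If $E(\Q)[2]=0$, then $\avg_\Sigma\rk E(K)\le\rk E(\Q)+\frac32$ for every family $\Sigma$.
\end{enumerate}
\end{theorem}

When $E$ has a rational point of order $2$, part (1) follows quickly from Bhargava's theorem on $2$-torsion in class groups of cubic fields \cite{quartic}. The content of the theorem lies in the remaining case, which includes $100\%$ of elliptic curves. To our knowledge, the only earlier bound for such curves over a positive proportion of cubic fields is conditional: assuming GRH, Cho \cite{Cho} bounded the average growth of the analytic rank by $7.5$. Unconditional results have concerned families of density zero. Keliher and Park \cite{KP} study cubic fields with a fixed quadratic resolvent, in a different ordering, and Shnidman and Weiss \cite{SWroots} study radical extensions when $E$ has a $3$-isogeny. For quadratic fields much more is known, by work of Smith \cite{Smith}.

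Part (1) is a special case of the following result.

\begin{theorem}\label{thm:abvar}
Let $A$ be an abelian variety over $\Q$ such that every composition factor of the Galois module $A[2]$ has dimension at most $2$. Then $\avg\rk A(K)$ is finite.
\end{theorem}

\subsection{Diophantine stability}

Following Mazur and Rubin \cite{MR}, we say that $E$ is \emph{diophantine stable} in $K$ if $E(K)=E(\Q)$. Let $w(K)=w(E/K)w(E/\Q)$ be the product of the two global root numbers.

\begin{theorem}\label{thm:stable}
Suppose that $E(\Q)[2]=0$. Then $E$ is diophantine stable in a positive proportion of cubic fields. More precisely, let $\Sigma$ be a family of totally real cubic fields on which $w(K)$ is constant.
\begin{enumerate}
\item If $w(K)=1$, then $E(K)=E(\Q)$ for at least $\frac13$ of $K\in\Sigma$.
\item If $w(K)=-1$, then for at least $\frac56$ of $K\in\Sigma$, the $2^\infty$-Selmer corank of $E$ grows by exactly $1$ in $K$.
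\end{enumerate}
\end{theorem}

In case (2), the rank itself grows by exactly $1$ if $\Sha(E/K)[2^\infty]$ is finite. Taking $E=X_1(11)$ in case (1) gives a concrete example.

\begin{corollary}\label{cor:eleven}
For at least $15\%$ of totally real cubic fields $K$, no elliptic curve over $K$ has a $K$-rational point of order $11$.
\end{corollary}

\subsection{2-Selmer groups}

The results above are deduced from the following bound.

\begin{theorem}\label{thm:selmer}
Suppose that $E(\Q)[2]=0$, and let $\Sigma$ be a family of cubic fields.
\begin{enumerate}
\item After removing a subset of $\Sigma$ of density zero, the average size of $\Sel_2(A_K)$ is at most $3$.
\item We have $\avg_\Sigma\dim_{\F_2}\Sel_2(A_K)\le\frac32$.
\end{enumerate}
\end{theorem}

No fields are removed in part (2). We do not know how to dispense with the exceptional set in part (1), and we do not prove a matching lower bound.

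\subsection{Methods}

Selmer averages are usually computed by counting orbits in a coregular representation, as in \cite{BS}. We know of no such representation for the groups $\Sel_2(A_K)$, and we use a product of two homogeneous spaces instead. Let $L$ be the cubic field cut out by a $2$-torsion point of $E$. The space of Bhargava cubes \cite{HCL} twisted by $L$ \cite{GS} is symplectic of dimension $8$, and it defines a maximal subgroup $H\subset\Sp_8$ isogenous to $\Res_{L/\Q}\SL_2$. Let $C$ be the cone over the Lagrangian Grassmannian. The generic orbits of $\PGSp_8$ on $(\Sp_8/H)\times C$ are indexed by cubic polynomials $f$, and the stabilizer is $A_K[2]$, where $K=\Q[x]/f$.

By the formalism of arithmetic invariant theory \cite{BG}, each Selmer element and each generator $\theta$ of $K$ then give a rational orbit. As in \cite{SWcyc}, we do not write this orbit down, and we read off its integrality from the local conditions on the cohomology class. We find that its component in $\Sp_8/H$ has denominator equal to the index $a$ of $\Z[\theta]$, which is typically at least $|D_K|^{1/4}$. Points with a large denominator correspond to closed orbits of large volume (compare \cite{BR,GO}), and these equidistribute by the theorem of Einsiedler, Margulis, Mohammadi and Venkatesh \cite{EMMV}. The power saving in that theorem allows us to use a small power of $|D_K|$ generators for each field, and to sieve them. We keep only those for which $a$ is squarefree and the relevant form of $H$ is anisotropic.

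The main difficulty is the cusp. A mass formula for short vectors bounds its contribution by the size of the main term, which is not quite enough. We gain a further power by moving lattices along torus orbits at small split primes, a device reminiscent of \cite{EV}.

\subsection{Outline}

In Section \ref{sec:param}, we attach rational orbits to Selmer elements, and in Section \ref{sec:integral}, we study their integrality. Section \ref{sec:count} contains the orbit count. In Section \ref{sec:selmer}, we choose the generators and prove Theorem \ref{thm:selmer}. The applications are proved in Section \ref{sec:ranks}.

\section{Twisted cubes and Lagrangian subspaces}\label{sec:param}

Until the end of Section \ref{sec:selmer}, we fix $E\colon y^2=f_E(x)$, where $f_E\in\Z[x]$ is a monic irreducible cubic with no quadratic term, and we put $L=\Q[x]/f_E$.

For an \'etale cubic algebra $K$ over a field $k$ of characteristic $0$, let $V_K\subset\F_2[\Hom(K,\bar k)]$ be the Galois module of elements with coefficient sum zero. It is a direct summand of the permutation module. We have $E[2]=V_L$, and for a cubic field $K$,
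\[A_K[2]=M_K:=V_K\otimes V_L.\]
Since the isogeny $E\times A_K\to\Res_{K/\Q}E$ has odd degree,
\begin{equation}\label{eq:split}
\Sel_2(E/K)=\Sel_2(E/\Q)\oplus\Sel_2(A_K).
\end{equation}
Shapiro's lemma gives $\Sha^1(\Q,V_L)=0$, and hence $\Sha^2(\Q,V_L)=0$ by duality. A superscript $0$ on an algebra denotes its elements of trace zero, and a tilde on a field denotes its Galois closure.

\subsection{Twisted cubes}

Let $U=\Q x\oplus\Q y$, with the symplectic form $\langle x,y\rangle=1$. The group $S_3$ acts on the symplectic space $U^{\otimes3}$, and we let $R$ be the twist of this space by $L$. Put $e=x^{\otimes3}$ and $e^*=y^{\otimes3}$. Let $e_i$ be the monomial with $y$ in position $i$ only, and $e_i^*$ the monomial with $x$ in position $i$ only. Then $R=\Q\oplus L\oplus L\oplus\Q$, where $(r,b,c,d)$ stands for $re+\sum b_ie_i+\sum c_ie_i^*+de^*$, and $b_i,c_i$ are the conjugates of $b,c$. We give $R$ the self-dual lattice $R(\Z)=\Z\oplus\cO_L\oplus\mathfrak d_L^{-1}\oplus\Z$, where $\mathfrak d_L$ is the different.

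Let $G=\Sp(R)$ and $\bar G=\PGSp(R)$. The map $\Res_{L/\Q}\SL_2\to G$ has kernel $V_L$. Its image $H$ is the preimage in $G$ of $\bar H=\Res_{L/\Q}\PGL_2\subset\bar G$. Over $\overline\Q$, the quotient $\Lie G/\Lie H\simeq(\Sym^2U)^{\otimes3}$ is irreducible, so $H$ is a maximal connected subgroup of $G$. The $H$-invariant polynomials on $R$ are generated by the hyperdeterminant
\[\Delta=(rd-\Tr bc)^2-4\sum_{i<j}b_ic_ib_jc_j+4r\Nm c+4d\Nm b.\]

Let $Z=G/H=\bar G/\bar H$, with base point $z_0$. A point $z=gz_0\in Z(k)$ has a stabilizer $H_z\subset G$ and a quartic form $\Delta_z=\Delta\circ g^{-1}$, where $g\in G(\bar k)$. It also has a class in $H^1(k,\bar H)$, that is, a quaternion algebra $B_z$ over $L\otimes k$. The simply connected cover $\tilde H_z$ of $H_z$ is the norm one group of $B_z$. Let $\Zan$ be the set of $z\in Z(\Q)$ such that $B_z$ is a division algebra, or equivalently, such that $H_z$ is anisotropic.

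\begin{lemma}\label{lem:torus}
Let $z\in\Zan$ and $0\ne w\in R(\Q)$. Then $\Delta_z(w)$ is neither zero nor a square. The stabilizer $T$ of $w$ in $H_z$ is a torus of dimension $2$, whose weights on $R$ are $0,0,\pm\chi_1,\pm\chi_2,\pm\chi_3$, with $\sum\chi_i=0$. The Galois module $X^*(T)\otimes\Q$ is irreducible, and no rational Lagrangian containing $w$ is $T$-stable.
\end{lemma}

\begin{proof}
Put $d=\Delta_z(w)$. If $d=0$, then $w$ is unstable, and $H_z$ is isotropic by Kempf's rational form of the Hilbert--Mumford criterion \cite{Kempf}. So $d\ne0$, and over $\overline\Q$ we may move $(z,w)$ to $(z_0,e+\sqrt d\,e^*)$. This is the unique expression of $w$ as a sum of two pure tensors, and the two summands pair to $\pm\sqrt d$. If $d$ were a square, then each would be rational and would determine a rational Borel subgroup of $H_z$.

The stabilizer of $w$ fixes both summands, so it is the image of the group of triples $(\mathrm{diag}(t_i,t_i^{-1}))_i$ with $t_1t_2t_3=1$, and $\chi_i=t_i^2$. The characters $\pm\chi_i$ are the weights on $w^\perp/w$. Galois permutes them as it permutes the embeddings of the sextic field $L(\sqrt d)$, hence transitively. The last two claims follow.
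\end{proof}

\subsection{Lagrangian subspaces}

Let $C\subset\wedge^4R$ be the variety of non-zero Pl\"ucker vectors of Lagrangian subspaces. It is homogeneous under $G$, of dimension $11$, with stabilizer $\SL_4\ltimes\mathbb G_a^{10}$. A similitude $g$ with multiplier $m$ acts on $C$ by $m^{-2}\wedge^4g$, and this defines an action of $\bar G$. Put $Y=Z\times C$.

Let $\cB$ be the variety of separable polynomials $f=x^3+Ix+J$, and write $t\cdot f=x^3+t^2Ix+t^3J$. For $f\in\cB(k)$, let $K_f=k[x]/f$, and abbreviate $V_{K_f}$ and $M_{K_f}$ to $V_f$ and $M_f$. Recall (see \cite{BS}) that $I$ and $J$ are, up to constants, the $\PGL_2$-invariants of the binary quartic $q_f=x^3y+Ixy^3+Jy^4$, and that the stabilizer of $q_f$ is $V_f$. This is the $2$-torsion of the curve $y^2=f(x)$, acting on the $x$-line. Its non-trivial elements are the involutions
\begin{equation}\label{eq:involution}
g_\theta\colon\quad y\mapsto x-\theta y,\qquad x-\theta y\mapsto f'(\theta)y,
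\end{equation}
of determinant $-f'(\theta)$, where $\theta$ is a root of $f$. In this way, $M_f$ becomes the subgroup of $\bar H$ consisting of the triples in $V_f^3$ with product $1$.

Fix a basis $c,c'$ of $\cO_L^0$, and define
\[\omega_f=(1,0,-I/3,-2J)\wedge(0,1,0,I)\wedge(0,0,c,0)\wedge(0,0,c',0).\]
These four vectors span a Lagrangian $W_f$, so $y_f=(z_0,\omega_f)$ lies in $Y(k)$.

\begin{proposition}\label{prop:stab}
If $y_{f_1}$ and $y_{f_2}$ lie in the same $\bar G$-orbit, then $f_1=f_2$. The stabilizer of $y_f$ in $\bar G$ is $M_f$.
\end{proposition}

\begin{proof}
We work over $\bar k$, and consider the action of $\bar H=\PGL_2^3$ on $\omega_f$. Four vectors of $U\otimes(U\otimes U)$ form a $4\times4$ matrix with entries in $U$, whose determinant defines an equivariant map $\wedge^4R\to\Sym^4U$. There is one such map for each of the three factors. Up to a non-zero constant, each sends $\omega_f$ to
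\[\det\begin{pmatrix}x&-Iy/3&-Iy/3&-Ix/3-2Jy\\ y&x&x&Iy\\0&y&-y&0\\0&-y&0&x\end{pmatrix}=-2q_f.\]
This proves the first claim, and shows that the stabilizer lies in $V_f^3$. That group is the product of $M_f$ and the diagonal copy of $V_f$.

The preimage $\tilde V$ of $V_f$ in $\SL_2$ is a quaternion group. Under its diagonal action, $R=W\otimes U$, where $W=\Hom_{\tilde V}(U,R)$ has dimension $4$. The space $W$ contains the three maps which tensor with the invariant $x\otimes y-y\otimes x$. It also contains the maps $U\to\Sym^3U$ which contract with $q_f$ and with its Hessian $x^4-2Ix^2y^2-8Jxy^3+I^2y^4$. The values of these maps at $y$ span $W_f$, so $W_f=W\otimes y$. By \eqref{eq:involution}, no non-trivial diagonal element preserves $W_f$.

On the other hand, $M_f$ is generated by the images of $g\otimes g\otimes1$ and its permutations, for $g\in\tilde V$ of order $4$. These are involutions of trace zero which commute with $\tilde V$. They therefore preserve $W\otimes y$, and act on it with eigenvalues $1,1,-1,-1$. Hence they fix $\omega_f$.
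\end{proof}

Fix rational invariant forms of top degree on $\bar G$ and $\bar H$. They induce such forms on $G$, $Z$, $H_z$ and $\tilde H_z$. All local measures on these varieties come from these forms.

\begin{corollary}\label{cor:orbits}
The union $Y^\circ$ of the $\bar G$-orbits of the points $y_f$ is open in $Y$.
\begin{enumerate}
\item The $\bar G(k)$-orbits in $Y^\circ(k)$ above $f\in\cB(k)$ are in bijection with the kernel of $H^1(k,M_f)\to H^1(k,\bar G)$.
\item There is a rational invariant form $d\omega$ on $C$ such that $dz\wedge d\omega$ pulls back to $dg\wedge dI\wedge dJ$ under $(g,f)\mapsto gy_f$.
\end{enumerate}
\end{corollary}

\begin{proof}
The quotient of $\bar G\times\cB$ by the groups $M_f$ maps injectively to $Y$. Both are smooth and irreducible of dimension $38$, so this map is an open immersion. Part (1) is then standard \cite{BG}.

On the chart where $\omega$ is $s$ times the Pl\"ucker vector of the graph of a symmetric matrix $\mathsf X$, the invariant form on $C$ is $s^4\,ds\wedge d\mathsf X$. It is therefore homogeneous of degree $5$. The pullback in (2) is invariant and nowhere zero, so it is a constant times $(\disc f)^j\,dg\wedge dI\wedge dJ$. Since $t\omega_f$ is the translate of $\omega_{t\cdot f}$ by a diagonal matrix depending only on $t$, we have $5=5+6j$. Thus $j=0$, and we rescale $d\omega$.
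\end{proof}

\subsection{Rational orbits attached to Selmer elements}

Call a cubic field $K$ \emph{generic} if neither $D_K$ nor $D_KD_L$ is a square. Then $\Gamma=\Gal(\tilde K\tilde L/\Q)$ is $S_3\times\Gal(\tilde L/\Q)$, and $M_K$ is an irreducible $\Gamma$-module.

\begin{proposition}\label{prop:rational}
Let $f\in\cB(\Q)$ be such that $K=K_f$ is a generic cubic field. Then every $\xi\in\Sel_2(A_K)$ corresponds to a $\bar G(\Q)$-orbit above $f$.
\end{proposition}

\begin{proof}
Let $\Theta$ be the preimage of $M_K$ in $G$, which is a central extension of $M_K$ by $\mu_2$. As $H^1(\Q,G)$ is trivial, it is enough to lift $\xi$ to $H^1(\Q,\Theta)$.

Repeat our constructions with $(K,f_E)$ in place of $(L,f)$. This gives a symplectic space $R'$, embeddings $M_K\subset\Res_{K/\Q}\PGL_2\subset\PGSp(R')$, and a second extension $\Theta'$. By \eqref{eq:split}, $\xi$ defines a locally soluble $2$-covering of $E_K$. This covering maps to the conic given by the image of $\xi$ in $H^1(K,\PGL_2)$, so that image is trivial. Hence $\xi$ lifts to $H^1(\Q,\Theta')$.

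It remains to show that $\Theta\simeq\Theta'$. In each extension, the nine pure tensors of $V_K\otimes V_L$ lift to involutions, and the other six non-zero elements lift to elements of order $4$. Central extensions of an $\F_2$-vector space by $\mu_2$ are classified by their squaring maps, so the two extensions are isomorphic over $\overline\Q$. The isomorphisms form a torsor under $\Hom(M_K,\mu_2)$. The lift $g\otimes g\otimes1$ does not depend on the sign of $g$, so Galois acts on both extensions through $\Gamma$. Finally, $H^1(\Gamma,\Hom(M_K,\mu_2))=0$, because the normal subgroup $A_3\subset S_3$ has odd order and no fixed vectors. The torsor is therefore trivial.
\end{proof}

\section{Integral orbits}\label{sec:integral}

Fix a finite set of primes $S_0$, containing the divisors of $6\disc f_E$, away from which the groups, homogeneous spaces and invariant forms above have good reduction. In this section, $p\notin S_0$. Let $F$ be the maximal unramified extension of $\Q_p$, with ring of integers $\cO$ and valuation $v$. Note that $C(\Z_p)$ consists of the primitive vectors in $C(\Q_p)$.

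Since $E$ has good reduction at $p$, Shapiro's lemma and \eqref{eq:split} show that all elements of $\Sel_2(A_K)$ are unramified at $p$, even if $p\mid D_K$. Our aim is to locate the orbits of unramified classes.

\subsection{Points with denominator $p$}

Define a valuation on $U\otimes F$ by
\[\mathrm{val}(\alpha x+\beta y)=\min(v(\alpha),v(\beta)-\tfrac12).\]
It corresponds to the midpoint of an edge in the tree of $\PGL_2(F)$. An element $g\in\GL_2(F)$ preserves this edge exactly when it shifts $\mathrm{val}$ by $\frac12v(\det g)$, and then it flips the edge if and only if $v(\det g)$ is odd. The vectors of non-negative valuation in $R(F)=(U\otimes F)^{\otimes3}$ form the lattice
\[\Lambda_p=\gamma_pR(\cO),\qquad\text{where }\gamma_p(r,b,c,d)=(r,pb,pc,p^2d).\]
If $g_1,g_2,g_3$ preserve the edge and an even number of them flip it, then $g_1\otimes g_2\otimes g_3$ preserves $\Lambda_p$ up to a scalar. The map $\gamma_p$ is a similitude with multiplier $p^2$, and we define
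\[Z^{(p)}=Z(\Q_p)\cap G(\cO)\gamma_p^{-1}z_0.\]

\begin{lemma}\label{lem:level}
The set $Z^{(p)}$ is a union of at most four $G(\Z_p)$-orbits, and has volume $p^3+O(p^2)$. If $z\in Z^{(p)}$, then $p\Delta_z$ is a primitive integral form on $R(\Z_p)$, and the stabilizer of $R(\Z_p)$ in $\tilde H_z(\Q_p)$ has volume $O(p^{-3})$.
\end{lemma}

\begin{proof}
The claim about $\Delta_z$ follows by evaluating $\Delta$ at $p^{-1}\gamma_p(r,b,c,d)=(r/p,b,c,pd)$.

Let $\cJ$ be the stabilizer of $\Lambda_p$ in $H(F)$. Elements of $H(F)$ are represented by triples with $\prod\det g_i=1$, so $\cJ$ contains every element which preserves the three edges. Its preimage in $\SL_2(F)^3$ is a bounded group containing an Iwahori subgroup, and hence is parahoric. The element $(x,y)\mapsto(y,-x)$ in a single factor does not preserve $\Lambda_p$, and the two vertices of each edge are exchanged by $\cJ$. So this parahoric is the Iwahori subgroup itself, and it is normalized by $\cJ$. Thus $\cJ$ is the stabilizer of the three edges. It is an extension of the group $V_L$ of even flips by the Iwahori subgroup $\cJ^\circ$ of $H(F)$.

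The group $\cJ^\circ$ comes from a smooth model of $H$ with connected fibers, whose Lie algebra has colength $3$ in the standard lattice. Its twisted forms therefore have volume $p^{-3}(1+O(1/p))$, and the same holds in the simply connected cover. By Lang's theorem, the $G(\Z_p)$-orbits in $Z^{(p)}$ correspond to $H^1(\F_p,V_L)$, and each stabilizer is an extension of $V_L(\F_p)$ by such a twisted form. These two finite groups have the same order, and $\vol G(\Z_p)=1+O(p^{-2})$. The lemma follows.
\end{proof}

\subsection{Unramified classes}

\begin{proposition}\label{prop:integral}
Let $f\in\cB(\Q_p)\cap\Z_p[x]$, and let $\xi\in H^1(\Q_p,M_f)$ be unramified.
\begin{enumerate}
\item If $\Z_p[x]/f$ is a maximal order, then $\xi$ corresponds to an orbit meeting $Z(\Z_p)\times C(\Z_p)$.
\item If $K_f$ is unramified and $v(\disc f)=2$, then $\xi$ corresponds to an orbit meeting $Z^{(p)}\times pC(\Z_p)$.
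\end{enumerate}
\end{proposition}

\begin{proof}
The class $\xi$ is given by a cocycle of $\Gal(F/\Q_p)$ with values in $M_f(F)$. Suppose that $g\in\bar G(\Q_p)$ satisfies $g^{-1}M_f(F)g\subset\bar G(\cO)$. Then the conjugated cocycle is a coboundary in $\bar G(\cO)$, by Lang's theorem. So $\xi$ corresponds to an orbit meeting $\bar G(\cO)g^{-1}y_f=G(\cO)g^{-1}y_f$.

In case (1), the order $\cO[x]/f$ is still maximal, so $f'(\theta)$ is a unit for every root $\theta\in F$. By \eqref{eq:involution}, we may take $g=1$, and $\omega_f$ is visibly primitive.

In case (2), we may label the roots $\theta_i\in\cO$ so that $v(\theta_1-\theta_2)=1$ and $\theta_3$ is simple modulo $p$. Apply a substitution $u\colon x\mapsto x+ry$, with $r\in\Z_p$, which moves $\theta_1$ and $\theta_2$ into $p\cO$. Then \eqref{eq:involution} shows that $g_{\theta_1}$ and $g_{\theta_2}$ shift $\mathrm{val}$ by $\frac12$. Hence $V_f$ preserves the edge, $M_f$ preserves $\Lambda_p$ up to scalars, and we may take $g=u^{-1}\gamma_p$.

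The translated polynomial is $x^3+a_2x^2+a_4x+a_6$, with $p\mid a_4$ and $p^2\mid a_6$. The pencil spanned by the corresponding quartic and its Hessian contains the numerator $x^4-2a_4x^2y^2-8a_6xy^3+\cdots$ of the duplication formula. So the description of $W_f$ in the proof of Proposition \ref{prop:stab} gives
\[u\omega_f=(1,0,-a_4/3,-2a_6)\wedge(0,1,2a_2/3,a_4)\wedge(0,0,c,0)\wedge(0,0,c',0).\]
The first vector, together with $p$ times each of the others, extends to a basis of $\Lambda_p$. The square of the multiplier of $\gamma_p$ is $p^4$, so $g^{-1}\omega_f$ is $p^{4-3}$ times a primitive vector.
\end{proof}

Now let $K$ be a generic cubic field. Over $KL$, both $V_K$ and $V_L$ have a distinguished functional, namely the coefficient of the tautological embedding. Their product sends each $\xi\in H^1(\Q,M_K)$ to a quadratic character $\chi_\xi$ of the absolute Galois group of $KL$.

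\begin{lemma}\label{lem:division}
Let $\theta\in\cO_K^0$ have minimal polynomial $f$, and suppose that $p\nmid D_K$ and $v(\disc f)=2$. Let $\xi\in\Sel_2(A_K)$. Suppose that $KL$ has a degree one prime $\mathfrak P\mid p$ such that $\chi_\xi(\mathfrak P)=-1$ and $\theta\bmod\mathfrak P$ is the simple root of $f\bmod p$. Then the orbit of $\xi$ above $f$ lies in $\Zan\times C(\Q)$.
\end{lemma}

\begin{proof}
At the prime $\mathfrak P\cap L$, the algebra $B_z$ is given by an unramified cocycle with values in $V_f\subset\PGL_2(F)$. In the notation of the previous proof, the hypothesis says that its value at Frobenius is $g_{\theta_1}$ or $g_{\theta_2}$. These have determinant of odd valuation, whereas the value of a coboundary does not. So $B_z$ is ramified at this prime.
\end{proof}

\section{Counting orbits}\label{sec:count}

In this section, we count orbits adelically, in the manner of \cite{Poonen}. Fix a finite set of primes $S\supset S_0$, and put $S_\infty=S\cup\{\infty\}$. For $v\in S_\infty$, fix a smooth compactly supported function $\Phi_v\ge0$ on $Y(\Q_v)$, which is $\bar G(\Z_v)$-invariant if $v$ is finite. The letter $a$ always denotes a positive squarefree integer prime to $S$.

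For $p\notin S$, let $\Phi_{a,p}$ be $\vol(\bar G(\Z_p))^{-1}$ times the characteristic function of $Z(\Z_p)\times C(\Z_p)$ if $p\nmid a$, and of $Z^{(p)}\times pC(\Z_p)$ if $p\mid a$. For $P\geq1$, define
\[\Phi_{a,P}(z,\omega)=\Phi_\infty(z_\infty,\omega_\infty/P)\prod_{p\in S}\Phi_p(z_p,\omega_p)\prod_{p\notin S}\Phi_{a,p}(z_p,\omega_p)\]
on $Y(\A)$, and put
\[\cN(a,P)=\sum_y\int_{\bar G(\A)}\Phi_{a,P}(g^{-1}y)\,dg.\]
Here, $y$ runs over the $\bar G(\Q)$-orbits in $\Zan\times C(\Q)$ with trivial stabilizer in $\bar G(\Q)$. Implied constants in this section may depend on $S$, on the $\Phi_v$, and on an arbitrarily small $\eps>0$.

\begin{theorem}\label{thm:count}
There is an absolute constant $\eta>0$ such that, for $1\le P\le N$,
\[\sum_{N\le a\le2N}\max\Big(0,\ \cN(a,P)-2\int_{Y(\A)}\Phi_{a,P}\Big)\ll N^{4-\eta}.\]
\end{theorem}

We write $[G]=G(\Q)\backslash G(\A)$, and similarly for other groups. Fix a Euclidean norm on $R(\R)$ for which some symplectic basis is orthonormal. Each $g\in G(\A)$ gives a self-dual lattice $\Lambda_g=R(\Q)\cap g_fR(\widehat\Z)$, with norm $\|g_\infty^{-1}w\|$. Let $t_1\le\dots\le t_4$ be its first four successive minima. By Siegel's reduction theory, $t_4\ll1$, and $\Lambda_g$ has a primitive Lagrangian sublattice $\Lambda^+$ with a basis of lengths $\asymp t_1,\dots,t_4$. By the covolume of a rational subspace, we mean that of its intersection with $\Lambda_g$.

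\subsection{Lagrangians in a cuspidal lattice}

\begin{lemma}\label{lem:lagr}
The number of rational Lagrangians of covolume $O(1)$ is $\ll t_1^{-\eps}\big(t_1^{-15/2}+t_1^{-6}t_4^{-2}\big)$.
\end{lemma}

\begin{proof}
First consider a self-dual lattice of rank $2k$, with a primitive Lagrangian sublattice of covolume $\delta'$ that is generated by vectors of length $O(1)$. The Lagrangians transverse to it are the graphs of rational symmetric matrices $\mathsf X$. Such a graph has covolume $\delta'^{-1}\mathrm{den}(\mathsf X)\det(1+\mathsf X'^2)^{1/2}$, where $\mathrm{den}(\mathsf X)=[\Z^k+\mathsf X\Z^k:\Z^k]$ and $\mathsf X'$ is the matrix of the graph in orthonormal coordinates. As $\mathsf X$ runs through a class modulo $\Z$, the matrix $\mathsf X'$ runs through a translate of a lattice of covolume $\asymp\delta'^{k+1}$ with a bounded fundamental domain. For $s>k+1$, both $\int\det(1+\mathsf X'^2)^{-s/2}\,d\mathsf X'$ and the Siegel series $\sum_{\mathsf X\bmod\Z}\mathrm{den}(\mathsf X)^{-s}$ converge. So the sum of the $(-s)$-th powers of the covolumes is $O_s(1)$. Hence there are $O(B^{k+1+\eps})$ transverse Lagrangians of covolume at most $B$.

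Now put $\delta=t_1t_2t_3t_4$. Let $W$ be a Lagrangian of covolume $O(1)$, and suppose that $V=W\cap\Q\Lambda^+$ has dimension $4-k$ and covolume $c$. The images of $W$ and $\Lambda^+$ in $V^\perp/V$ are transverse, of covolumes $O(1/c)$ and $O(\delta/c)$. The pairing between them has non-zero integral determinant, so $c\ll\delta^{1/2}$. By the previous paragraph, each $V$ arises from $O(c^{-k-1-\eps})$ choices of $W$. We sum $c^{-k-1}$ over $V$ in dyadic ranges, ignoring logarithms, and use that there are $O((r/t_1)^4)$ non-zero vectors of length at most $r$ in $\Lambda^+$.

The cases $k=0$ and $k=4$ contribute $O(1)$, and $k=3$ contributes $O(t_1^{-4})$. For $k=2$, choosing a reduced basis of $V$ shows that there are $O(c^4t_1^{-8})$ planes, and these contribute $O(ct_1^{-8})=O(t_1^{-15/2})$. For $k=1$, the space $V$ is the kernel of a vector in the dual of $\Lambda^+$, of length $r\asymp c/\delta$, with $t_4^{-1}\ll r\ll\delta^{-1/2}$. The contribution is
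\[\ll(\delta r)^{-2}\big(rt_4+r^2t_3t_4+r^3t_2t_3t_4+r^4\delta\big)\ll\delta^{-2}+t_1^{-5/2}(t_2t_3t_4)^{-3/2}\ll t_1^{-6}t_4^{-2}+t_1^{-7}.\qedhere\]
\end{proof}

\subsection{Mass in the cusp}

The support of $\Phi_{a,P}$ projects into a set $\cZ_a=\prod_v\cZ_{a,v}\subset Z(\A)$. Here, $\cZ_{a,v}$ is a fixed compact set for $v\in S_\infty$, and is $Z^{(p)}$ or $Z(\Z_p)$ at the other primes. By Lemma \ref{lem:level}, $\vol\cZ_a\ll a^{3+\eps}$. Define a measure on $[G]$ by
\[d\nu=\sum_{N\le a\le2N}\#\{z\in\Zan:g^{-1}z\in\cZ_a\}\,dg.\]

\begin{lemma}\label{lem:short}
The measure $\nu$ is supported where $t_1\gg N^{-1/4}$. For $t\le1$, we have $\nu\{t_1\le t\}\ll N^{4+\eps}t^8$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:level}, there is a fixed integer $n$, composed of primes in $S$, such that $na\Delta_z$ has integral coefficients on $\Lambda_g$ whenever $g^{-1}z\in\cZ_a$. If $w\in\Lambda_g$ is non-zero and has length at most $t$, then by Lemma \ref{lem:torus}, $d=\Delta_z(w)$ is a non-square of the form $b/na$, with $b\in\Z$ and $0<|b|\ll Nt^4$. This proves the first claim.

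Let $m(a,b)$ be the integral over $[G]$ of the number of such pairs $(z,w)$ with given $a$ and $b$. The variety $X_d=\{(z,w):\Delta_z(w)=d\}$ is homogeneous under $G$, and its stabilizer is the anisotropic torus $T$ of Lemma \ref{lem:torus}. Let $\mu_v$ be the measure, for the form $dz\wedge dw/d\Delta$, of the set of $(z,w)\in X_d(\Q_v)$ such that $z\in\cZ_{a,v}$ and $w\in R(\Z_v)$, or $\|w\|\le t$ if $v=\infty$. Each $G(\A)$-orbit contains at most $\#\Sha^1(\Q,T)$ rational orbits, so unfolding gives
\begin{equation}\label{eq:mass}
m(a,b)\le\#\Sha^1(\Q,T)\,\tau(T)\,L(1,T)\,\mu_\infty\prod_pL_p(1,T)^{-1}\mu_p.
\end{equation}
Here, $\tau$ is the Tamagawa number and $L(s,T)$ is the Artin $L$-function of $X^*(T)$. By Ono's formula \cite{Ono1}, the product of the first two factors is $\#H^1(\Q,X^*(T))\ll1$. The function $L(s,T)$ is a product of $L$-functions of non-trivial Hecke characters of conductor $N^{O(1)}$, so $L(1,T)\ll N^\eps$.

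If $p\notin S$ and $p\nmid ab$, then $X_d(\Z_p)$ is a single $G(\Z_p)$-orbit whose stabilizer is a torus over $\Z_p$. Hence $L_p(1,T)^{-1}\mu_p=\vol G(\Z_p)\le1$. At any other prime, $\mu_p$ is unchanged when $d$ is multiplied by the fourth power of a unit. Integrating over these multiples gives
\[\mu_p\ll|d|_p^{-1}\vol\{(z,w)\in\cZ_{a,p}\times R(\Z_p):v_p(na\Delta_z(w))=v_p(b)\},\]
with an absolute constant. Similarly, scaling $w$ by the elements of $[1,2]$ gives $\mu_\infty\ll|d|^{-1}t^8$. The factors $|d|_v^{-1}$ cancel by the product formula.

For $p\in S$, let $\pi_p(k)$ be the displayed volume when $v_p(b)=k$. For $p\notin S$, let $\pi_p(k)$ be the maximum, over the at most five orbits of $z\in Z(\Z_p)\cup Z^{(p)}$, of the measure of the set of $w$ at which the primitive multiple of $\Delta_z$ has valuation $k$. These numbers do not depend on $a$, and $\sum_{k\ge1}\pi_p(k)\ll1/p$. With $\pi(b)=\prod_{p\mid b}\pi_p(v_p(b))$, we obtain
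\begin{equation}\label{eq:mab}
m(a,b)\ll N^{3+\eps}t^8\pi(b)\qquad\text{and}\qquad\sum_{0<|b|\ll N}\pi(b)\ll N^\eps.
\end{equation}
Now sum over $a$ and $b$.
\end{proof}

When all four minima have size $t$, the exponents in Lemmas \ref{lem:lagr} and \ref{lem:short} cancel exactly. The next lemma gives a saving in this range.

\begin{lemma}\label{lem:spread}
For $t\le1$, we have $\nu\{t_1\le t,\ t_4\le t^{1/2}\}\ll N^{4+\eps}t^{8+1/4}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:short}, we may assume that $N$ is large and $N^{-1/4}\ll t\le N^{-\eps}$. Put $Q=t^{-1/4}$, and let $\cP$ be the set of primes in $[Q,2Q]$ which split completely in $L$. Let $\cP_{a,b}$ be the set of $q\in\cP$ modulo which $nab$ is a non-zero square. Only $O(1)$ primes of $\cP$ divide $nab$, and for fixed $b$,
\[\sum_{j\le2N}\Big(\sum_{q\in\cP}\Big(\frac{njb}q\Big)\Big)^2\ll N\#\cP+Q^2(\#\cP)^2.\]
So $\#\cP_{a,b}\gg Q/\log Q$ for all but $O(N^{1+\eps}/Q)$ values of $a$. By \eqref{eq:mab}, the exceptional pairs $(a,b)$ contribute $O(N^{4+\eps}t^8/Q)$, which is acceptable.

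Fix one of the other pairs. In the unfolding \eqref{eq:mass}, we fix $(z,w)$ and $g$, and the inner integral runs over the lattices $\Lambda_{\tau g}$, with $\tau\in[T]$. It suffices to show that the set $\cE\subset[T]$ on which $t_4\le t^{1/2}$ has probability $O(N^\eps/Q)$.

Let $\cE'\supset\cE$ be the set on which $t_4<1$. Vectors of length less than $1$ pair to zero, so for $\tau\in\cE'$, they span a Lagrangian $W_\tau$ containing $w$. For $q\in\cP_{a,b}$, the torus $T$ splits over $\Q_q$, and $\Lambda_{\tau g}\otimes\Z_q$ is the sum of its weight spaces. Choose a cocharacter $\mu$ which pairs to $1,-1,0$ with $\chi_1,\chi_2,\chi_3$, and put $u_q=\mu(q)\in T(\Q_q)$. Say that $q$ is \emph{expanding} at $\tau\in\cE'$ if $W_\tau$ has strictly larger covolume in both $\Lambda_{u_q\tau g}$ and $\Lambda_{u_q^{-1}\tau g}$ than in $\Lambda_{\tau g}$.

We claim that all but $O(\log N)$ primes of $\cP_{a,b}$ are expanding at $\tau$. In a reduced basis of $\Lambda_{\tau g}$, the form $na\Delta_z$, the symplectic form, the vector $w$ and a primitive Pl\"ucker vector $\omega$ of $W_\tau$ all have integer coordinates of size $N^{O(1)}$. As $\Lie T$ is the annihilator of $\Delta_z$ and $w$ in $\Lie G$, it contains a non-zero integer matrix $\Xi$ of size $N^{O(1)}$. Distinct characters of $T$ take distinct values on $\Xi$, because $X^*(T)\otimes\Q$ is irreducible. Write $\omega=\sum_{\chi\in\mathcal X}\omega_\chi$ as a sum of $j$ non-zero weight vectors. Then $\omega,\Xi\omega,\dots,\Xi^{j-1}\omega$ are linearly independent, and they remain so modulo all but $O(\log N)$ primes $q$. For these $q$, every $\omega_\chi$ is non-zero modulo $q$. The set $\mathcal X$ is Galois stable, and it is not $\{0\}$ by Lemma \ref{lem:torus}. So it spans $X^*(T)\otimes\Q$ and has sum zero, and hence $\mu$ takes both signs on it. Thus both $u_q$ and $u_q^{-1}$ increase the $q$-adic norm of $\omega$, which proves the claim.

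If $\tau\in\cE$, then $q\Lambda_{\tau g}\subset\Lambda_{u_q\tau g}$ and $qt^{1/2}<1$. So $u_q\tau\in\cE'$ and $W_{u_q\tau}=W_\tau$. In particular, if $q$ is expanding at $\tau$, then it is not expanding at $u_q\tau$. Translation by $u_q$ preserves the probability measure on $[T]$, so
\[\big(\#\cP_{a,b}-O(\log N)\big)\,\mathrm{Prob}(\cE)\le\sum_{q\in\cP_{a,b}}\mathrm{Prob}\{\tau\in\cE':q\text{ is not expanding at }\tau\}\ll\log N.\]
This gives the required bound.
\end{proof}

\subsection{Equidistribution}

We use the following case of \cite[Thm.\ 1.5]{EMMV}. Fix a relatively compact open neighborhood $\Omega=\Omega_\infty\times G(\widehat\Z)$ of the identity in $G(\A)$.

\begin{theorem}[Einsiedler--Margulis--Mohammadi--Venkatesh]\label{thm:EMMV}
Let $\tilde H$ be a simply connected semisimple group over $\Q$, and let $\iota\colon\tilde H\to G$ be a homomorphism with finite kernel, whose image is a maximal connected subgroup over $\overline\Q$. Let $g\in G(\A)$, let $\mu$ be the invariant probability measure on $\iota([\tilde H])g\subset[G]$, and let $m$ be the Haar measure on $g^{-1}\iota(\tilde H(\A))g$ which projects to $\mu$. Then, for $\phi\in C_c^\infty([G])$,
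\[\Big|\int\phi\,d\mu-\int_{[G]}\phi\Big|\ll m(\Omega)^\kappa\,\mathcal S(\phi).\]
The exponent $\kappa>0$, the implied constant, and the Sobolev norm $\mathcal S$ are independent of $\tilde H$, $\iota$ and $g$.
\end{theorem}

The norm $\mathcal S$ involves finitely many archimedean derivatives, weighted by fixed powers of the level and of the height in the cusp.

\begin{proof}[Proof of Theorem $\ref{thm:count}$]
We have $\tau(G)=1$, $\tau(\bar G)=2$ and $\bar G(\A)=\bar G(\Q)G(\A)\bar G(\widehat\Z)$. Since $\Phi=\Phi_{a,P}$ is $\bar G(\widehat\Z)$-invariant,
\[\cN(a,P)\le\int_{[\bar G]}\sum_{y\in\Zan\times C(\Q)}\Phi(g^{-1}y)\,dg=2\int_{[G]}\sum_{y\in\Zan\times C(\Q)}\Phi(g^{-1}y)\,dg.\]
Let $\rho=N^{-\eta'}$ for a small $\eta'>0$. Choose a $G(\widehat\Z)$-invariant function $\beta\colon[G]\to[0,1]$ with bounded derivatives, which is $1$ where $t_1\ge\rho$ and $0$ where $t_1\le\rho/2$. We split the last integral using $\beta$ and $1-\beta$.

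If $\Phi(g^{-1}(z,\omega))\ne0$, then the Lagrangian of $\omega$ has covolume $\asymp P/a\le1$, and each Lagrangian arises from $O(1)$ such $\omega$. We apply Lemmas \ref{lem:lagr}, \ref{lem:short} and \ref{lem:spread} on each range $t/2<t_1\le t$. Summed over $a$, the part with $1-\beta$ is
\begin{equation}\label{eq:cusp}
\ll N^{4+\eps}\sum_{t=2^{-j}\rho,\ j\ge0}\big(t^8\cdot t^{-15/2}+t^{8+1/4}\cdot t^{-8}\big)\ll N^{4+\eps}\rho^{1/4}.
\end{equation}

For $z'\in\cZ_a$, put $\phi_{z'}(g)=\beta(g)\sum_{\omega\in C(\Q)}\Phi(z',g^{-1}\omega)$, and put $\phi_{z'}=0$ for other $z'\in Z(\A)$. These functions have bounded level. Their derivatives are $O(\rho^{-O(1)})$ by Lemma \ref{lem:lagr}, since scaling $\omega$ commutes with $G$. So $\mathcal S(\phi_{z'})\ll\rho^{-O(1)}$. As $\SL_4\ltimes\mathbb G_a^{10}$ has trivial $H^1$ and Tamagawa number $1$, we also have
\[\int_{[G]}\phi_{z'}\le\int_{C(\A)}\Phi(z',\omega)\,d\omega.\]
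The part with $\beta$ unfolds to
\begin{equation}\label{eq:unfold}
\sum_{z\in G(\Q)\backslash\Zan}\int_{H_z(\A)\backslash G(\A)}\int_{[H_z]}\phi_{g^{-1}z}(hg)\,dh\,dg.
\end{equation}
The fundamental group of $H_z$ is $V_L$, and $V_L(\Q)$, $\Sha^1(\Q,V_L)$ and $\Sha^2(\Q,V_L)$ all vanish. Hence $\tau(H_z)=1$ by \cite{Ono2}, and $H_z$ satisfies the Hasse principle by \cite[\S4]{Sansuc}. The orbits $G(\A)z$ in \eqref{eq:unfold} are therefore disjoint subsets of $Z(\A)$.

The inner integral in \eqref{eq:unfold} is an average of integrals over the sets $\iota([\tilde H_z])hg$, with $h\in H_z(\A)$, and Theorem \ref{thm:EMMV} applies to each of them. Since $V_L(\Q)=\Sha^1(\Q,V_L)=0$, the measure $m$ is the image of the Tamagawa measure on $\tilde H_z(\A)$. So $m(\Omega)$ is a product of local volumes, which depend only on $g^{-1}z\in\cZ_a$. They are bounded at $S_\infty$, they are $O(p^{-3})$ at $p\mid a$ by Lemma \ref{lem:level}, and they are at most $1$ elsewhere. Thus $m(\Omega)\ll N^{-1}$, and \eqref{eq:unfold} is at most
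\[\int_{Y(\A)}\Phi+O\big(N^{3+\eps-\kappa}\rho^{-O(1)}\big).\]
We sum over $a$, add \eqref{eq:cusp}, and take $\eta'$ sufficiently small.
\end{proof}

\section{The average size of the Selmer group}\label{sec:selmer}

We now prove Theorem \ref{thm:selmer}. Fix a small $\eps>0$, and a finite set $S\supset S_0$ containing all primes up to $1/\eps$. In this section, the constant in $O(\eps)$ is independent of $\eps$ and $S$, and $X$ is large in terms of both. Let $d_K$ be the prime-to-$S$ part of $|D_K|$, and put
\[\sigma(K)=\prod_{p\mid d_K}(1-1/p)^2.\]
Fix \'etale cubic algebras $K_v$ for $v\in S_\infty$, and let $\mathcal F$ be the set of cubic fields with these completions and with $X<d_K\le2X$. Put $\alpha=\prod_{v\in S_\infty}\#\Aut K_v$ and $\varphi_S=\prod_{p\in S}(1-1/p)$. The Davenport--Heilbronn theorem with local conditions \cite[Thm.\ 8]{BST} gives
\begin{equation}\label{eq:DH}
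\#\mathcal F\sim\frac{\varphi_SX}{2\alpha}\prod_{p\notin S}(1-p^{-3})=(1+O(\eps))\frac{\varphi_SX}{2\alpha}.
\end{equation}

\begin{proposition}\label{prop:weighted}
There is a subset $\mathcal F'\subset\mathcal F$, omitting $O(X^{1-c})$ fields for some $c>0$, such that
\[\sum_{K\in\mathcal F'}\sigma(K)\big(\#\Sel_2(A_K)-1\big)\le(2+O(\eps))\,\#\mathcal F.\]
\end{proposition}

By class field theory, only $X^{1/2+o(1)}$ fields in $\mathcal F$ have $D_K$ in a given square class. So we may omit the fields which are not generic.

\subsection{Selmer elements at small primes}

To apply Lemma \ref{lem:division}, we need many small primes at which $\chi_\xi$ is non-trivial. They are supplied by a standard large sieve argument, in the style of \cite{DK}.

\begin{lemma}\label{lem:primes}
Fix $\gamma>0$. For all but $(\log X)^{O_\gamma(1)}$ generic $K\in\mathcal F$, the following holds. For every non-zero $\xi\in\Sel_2(A_K)$ and every power of two $Q\in[X^\gamma,X]$, at least $Q/(20\log Q)$ primes $p\in(Q,2Q]$ with $p\nmid D_K$ lie below a degree one prime $\mathfrak P$ of $KL$ with $\chi_\xi(\mathfrak P)=-1$.
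\end{lemma}

\begin{proof}
Let $\rho_K$ be the two-dimensional Artin representation of $K$. Put $\rho_0=\Ind_L^\Q1$, $\rho_1=\rho_K\otimes\rho_0$ and $\rho_2=\Ind_{KL}^\Q\chi_\xi$. The number of suitable $\mathfrak P$ above $p$ is at most $9$, and equals half the trace of $\Frob_p$ on $\rho_0+\rho_1-\rho_2$. Fix $Q$, and call $K$ bad if $\rho_1$, or some $\rho_2$, satisfies $|\sum_p\mathrm{tr}\,\rho(\Frob_p)|\ge Q/(\log Q)^2$. By the prime ideal theorem for $L$, it is enough to bound the number of bad fields. Choose one such representation $\varrho_K$ for each bad $K$.

We claim that if $\varrho$ is an irreducible constituent of $\varrho_K$, then the subgroup $\mathcal K=\ker\varrho\cap\Gal(\overline\Q/\tilde L)$ fixes $K$. For $\rho_1$, this holds because its restriction to $\tilde L$ is $\rho_K^{\oplus3}$. For $\rho_2$, note that $H^1(\Gamma,M_K)=0$ and $M_K$ is irreducible, so $\xi$ cuts out an extension of $\tilde K\tilde L$ with group $M_K$. On this group, $\rho_2$ is a sum of non-trivial characters. If the normal subgroup $\mathcal K$ did not fix $K$, it would contain an element acting as a $3$-cycle. Taking commutators, its image would contain $M_K$, which is impossible. This proves the claim. It follows that each $\varrho_K$ shares a constituent with $O(1)$ of the others.

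Let $a_K(n)$ be the multiplicative function supported on squarefree $n$ prime to $S$ and $D_K$, with $a_K(p)=\mathrm{tr}\,\varrho_K(\Frob_p)$. The $\varrho_K$ are self-dual sums of monomial representations. So if $\varrho_K$ and $\varrho_{K'}$ have no common constituent, then $L(s,\varrho_K\otimes\varrho_{K'})$ is a product of entire Hecke $L$-functions of conductor $X^{O(1)}$. The series $\sum a_K(n)a_{K'}(n)n^{-s}$ equals this $L$-function times a function which is holomorphic and of size $X^{o(1)}$ on $\mathrm{Re}\,s\ge\frac34$. Hence, for $B\geq2$,
\[\sum_na_K(n)a_{K'}(n)e^{-n/B}\ll B^{3/4}X^{O(1)}.\]
For any pair, this sum is $O(B(\log B)^{80})$. Take $B=(2Q)^k$, with $k$ large in terms of $\gamma$. As $\#\mathcal F\ll X$, the absolute values in each row of this Gram matrix have sum $O(B(\log B)^{80})$. By duality,
\[\sum_{K\text{ bad}}\Big|\sum_na_K(n)\Big|^2\ll B^2(\log B)^{80},\]
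where $n$ runs over the products of $k$ distinct primes in $(Q,2Q]$. Each inner sum is $\frac1{k!}(\sum_pa_K(p))^k+O(Q^{k-1})$, so it has size $\gg B/(\log Q)^{2k}$. The lemma follows.
\end{proof}

\subsection{Choosing generators}

For $v\in S_\infty$, choose $f_v\in\cB(\Q_v)$ defining $K_v$, with integral coefficients if $v$ is finite. Let $\psi_v\ge0$ be a non-zero smooth function supported in a small neighborhood of $f_v$. We take the neighborhoods so small that all their elements define $K_v$, and that $\prod_{v\in S_\infty}|\disc|_v$ lies in an interval $[\delta,(1+\eps)\delta]$ on their product. Put $\Psi=\prod_v\int\psi_v\,dI\,dJ$, and
\[\lambda=X^{\eta_1},\qquad P=X^{1/4}\lambda,\qquad N=(\delta P^6/2X)^{1/2}\asymp X^{1/4}\lambda^3,\]
where $\eta_1=\min(\eta,1)/100$.

For $K\in\mathcal F$, give each non-zero $\theta\in\cO_K^0$ the weight
\[\psi(\theta)=\psi_\infty(P^{-1}\cdot f_\theta)\prod_{p\in S}\psi_p(f_\theta),\]
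where $f_\theta$ is its minimal polynomial. Let $a(\theta)$ be the prime-to-$S$ part of $[\cO_K:\Z[\theta]]$. If $\psi(\theta)\ne0$, then the product formula gives
\begin{equation}\label{eq:index}
\delta P^6\le a(\theta)^2d_K\le(1+\eps)\delta P^6,
\end{equation}
so $N\le a(\theta)\le N\sqrt{2+2\eps}$. Say that $\theta$ is \emph{good} for $\xi\in\Sel_2(A_K)$ if $a(\theta)$ is squarefree and prime to $d_K$, and the orbit of $\xi$ above $f_\theta$ lies in $\Zan\times C(\Q)$.

\begin{lemma}\label{lem:generators}
For all but $O(X^{1-c})$ fields $K\in\mathcal F$, and all non-zero $\xi\in\Sel_2(A_K)$,
\[\sum_{\theta\text{ good for }\xi}\frac{\psi(\theta)}{a(\theta)}\ge(1-O(\eps))\,\sigma(K)\,\frac{\alpha\Psi}{\delta P}.\]
\end{lemma}

\begin{proof}
A reduced basis $\theta_1,\theta_2$ of $\cO_K^0$ has lengths $\asymp X^{1/4}/s$ and $X^{1/4}s$, for some power of two $s\ge1$. The index of $\Z[m\theta_1+n\theta_2]$ is $|F_K(m,n)|$, for an irreducible integral binary cubic form $F_K$ which determines $K$. Its coefficients lie in a box with sides $\asymp X^{1/4}(s^{-3},s^{-1},s,s^3)$. The first coefficient is non-zero, so the box contains $O(X)$ forms. Replacing $\theta_2$ by $\theta_2+j\theta_1$, for $|j|\le s^2$, shows that each field accounts for $\gg s^2$ of them. So there are $O(X/s^2)$ such fields, and we omit those with $s>\lambda^{1/2}$.

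The elements of non-zero weight have $|m|\ll\lambda s$ and $|n|\ll\lambda/s$. Put $y=\lambda^{1/100}$. Only $O(\lambda^2/y)$ of these pairs have $\gcd(m,n)>y$. For any other pair and any prime $p>y$, the proportion of forms in the box with $p^2\mid F(m,n)$ is $O(p^{-2}+\lambda^{3/2}X^{-1/4})$, and only $p\ll N^{1/2}$ can occur. After omitting $O(Xy^{-1/2}\log X)$ more fields, we may therefore assume that at most $\lambda^2y^{-1/2}$ of these elements have $p^2\mid a(\theta)$ for some $p>y$.

Fix a remaining field $K$. The Jacobian of $\theta\mapsto f_\theta$ is a rational multiple of $(\disc f_\theta/D_K)^{1/2}$. So the measures $|\disc f_\theta|_v^{-1/2}\,dI\,dJ$ multiply to the Tamagawa measure on $K^0\otimes\A$, and they give $\cO_K^0\otimes\Z_p$ volume $|D_K|_p^{1/2}$ for $p\notin S$. By counting lattice points in the plane, a sublattice of $\cO_K^0$ of index $j$ prime to $S$ has total weight $w_K/j+O(\lambda^{3/2})$, where
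\[w_K=(1+O(\eps))\,\alpha\Psi P^2(\delta d_K)^{-1/2}\asymp\lambda^2.\]
For $p\mid d_K$, the form $F_K$ is non-zero modulo $p$ and has a repeated root. So the condition $p\mid a(\theta)$ defines a union of at most two sublattices of index $p$. Let $\mathcal T$ be the set of $\theta$ with $a(\theta)$ prime to $d_K$. By inclusion-exclusion, there is a number $\sigma'\ge\sigma(K)\geq X^{-o(1)}$ such that $\mathcal T$ meets each sublattice of index $j$ prime to $S$ and $d_K$ in a set of weight
\begin{equation}\label{eq:equi}
\sigma'w_K/j+O(X^{o(1)}\lambda^{3/2}).
\end{equation}

For $p\notin S$ with $p\nmid d_K$, the condition $p^2\mid a(\theta)$ defines a union of at most four sublattices of index $p^2$. We apply \eqref{eq:equi} for $p\le y$, and the second paragraph for $p>y$. It follows that $a(\theta)$ is squarefree for all but a proportion $O(\eps)$ of the weight of $\mathcal T$.

Finally, we omit the exceptional fields of Lemma \ref{lem:primes}, with $\gamma$ small in terms of $\eps$. Then each $\xi\ne0$ has a set of primes $p\le y$ as in that lemma, with $\sum1/p\ge1/\eps$. For each of them, choose $\mathfrak P$, and write $\cO_K/p=\F_p\times\cO'$, where the first factor corresponds to $\mathfrak P$. The $\theta$ whose image in $\cO'$ is a scalar form a sublattice of index $p$. By \eqref{eq:equi} and Chebyshev's inequality, these sublattices cover all but a proportion $O(\eps)$ of the weight of $\mathcal T$. If $\theta\in\mathcal T$ lies in one of them and $a(\theta)$ is squarefree, then $\theta$ is good by Lemma \ref{lem:division}. So the good elements have weight at least $(1-O(\eps))\sigma(K)w_K$, and we conclude using \eqref{eq:index}.
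\end{proof}

\subsection{Proof of the Selmer bound}

\begin{proof}[Proof of Proposition $\ref{prop:weighted}$]
Let $v\in S_\infty$. Consider the classes in the Kummer image $A_{K_v}(\Q_v)/2\subset H^1(\Q_v,M_{f_v})$ which correspond to orbits. For each, choose an analytic section $s$ of $Y^\circ(\Q_v)\to\cB(\Q_v)$ near $f_v$, passing through that orbit. The class of $s(f)$ is locally constant, and we may assume that $\psi_v$ was chosen with support where it is constant. Choose a smooth compactly supported function $\phi_v\geq0$ on $\bar G(\Q_v)$ with integral $1$, left $\bar G(\Z_v)$-invariant if $v$ is finite. Let $\Phi_v$ be the sum over $s$ of the push-forwards of $\phi_v(g)\psi_v(f)/\#M_{f_v}(\Q_v)$ under the maps $(g,f)\mapsto gs(f)$. Then $\Phi_v$ has integral $\psi_v(f)$ over each Kummer orbit above $f$. By Corollary \ref{cor:orbits}(2),
\[\int_{Y(\Q_v)}\Phi_v\le\frac{\#A_{K_v}(\Q_v)/2}{\#A_{K_v}(\Q_v)[2]}\int\psi_v=|2|_v^{-2}\int\psi_v.\]
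For $p\notin S$, the sets $\bar G(\Z_p)$, $Z(\Z_p)$ and $C(\Z_p)$ have volume $1+O(p^{-2})$, and $\vol(pC(\Z_p))=p^{-5}\vol C(\Z_p)$. So Lemma \ref{lem:level} gives a constant $c_1$, independent of $S$, such that
\[\int_{Y(\A)}\Phi_{a,P}\le(1+O(\eps))\,\Psi P^5a^{-2}\prod_{p\mid a}(1+c_1/p).\]
The last product, extended by zero to the integers not prime to $S$, has mean value $(1+O(\eps))\varphi_S$. We sum over $N\le a\le N\sqrt{2+2\eps}$ and apply Theorem \ref{thm:count}, to obtain
\begin{equation}\label{eq:upper}
\sum_a\frac{\cN(a,P)}a\le(2+O(\eps))\frac{\Psi P^5\varphi_S}{4N^2}+O(N^{3-\eta})=(2+O(\eps))\frac{\Psi\varphi_SX}{2\delta P}.
\end{equation}
The error term is absorbed because $X/P\asymp N^3\lambda^{-10}$.

Let $\mathcal F'$ be the set of generic fields satisfying Lemma \ref{lem:generators}. Consider the triples $(K,\xi,\theta)$, where $K\in\mathcal F'$, $\xi\in\Sel_2(A_K)$ is non-zero, and $\theta$ is good for $\xi$. Since $K$ has no non-trivial automorphisms, Proposition \ref{prop:rational} attaches distinct rational orbits to distinct triples. Their stabilizers are $M_K(\Q)=0$. By Proposition \ref{prop:integral} and the choice of the $\Phi_v$, each orbit contributes at least $\psi(\theta)$ to $\cN(a(\theta),P)$. So the left hand side of \eqref{eq:upper} is at least
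\[(1-O(\eps))\frac{\alpha\Psi}{\delta P}\sum_{K\in\mathcal F'}\sigma(K)\big(\#\Sel_2(A_K)-1\big).\]
The result follows from \eqref{eq:DH}.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:selmer}$]
Enlarge $S$ to contain the primes defining $\Sigma$. We sum Proposition \ref{prop:weighted} over the finitely many choices of $(K_v)$ and over dyadic ranges. Thus, after omitting $O(X^{1-c})$ fields from $\Sigma(X)$, the average of $\sigma(K)\#\Sel_2(A_K)$ is at most $3+O(\eps)$.

We next show that
\begin{equation}\label{eq:sigma}
\avg\log\sigma(K)^{-1}=O(\eps).
\end{equation}
Apply the first paragraph of the proof of Lemma \ref{lem:generators} to all cubic fields with $X<|D_K|\le2X$. For $3<p\le(\log X)^2$, each box with $s\le\lambda^{1/2}$ contains $O(X/p)$ forms of discriminant divisible by $p$. So $O(X/p)$ of these fields have $p\mid D_K$, with an absolute constant. The larger primes contribute $O(1/\log X)$ to each $\log\sigma(K)^{-1}$. Since $\sum_{p\notin S}p^{-2}=O(\eps)$, this proves \eqref{eq:sigma}.

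By \eqref{eq:sigma}, we have $\sigma(K)\ge1-\sqrt\eps$ outside a set of density $O(\sqrt\eps)$. Letting $\eps\to0$, we find that
\begin{equation}\label{eq:trunc}
\avg_\Sigma\min(\#\Sel_2(A_K),2^r)\le3\qquad\text{for every }r\geq1.
\end{equation}
Part (1) follows by removing the fields with $\#\Sel_2(A_K)>2^{r(K)}$, where $r(K)$ tends to infinity sufficiently slowly with $|D_K|$.

For part (2), write $s=\dim_{\F_2}\Sel_2(A_K)$. We have $j\le2^{j-1}$ for integers $j\ge0$, and $\log_2x\le x$ for $x>0$. Hence
\[s\le\tfrac12\min(2^s,2^r)+2^{-r}\sigma(K)2^s+\log_2\sigma(K)^{-1}.\]
The usual $2$-descent bounds $s$ by $\log_2\#\Cl(KL)+O(1)\ll\log|D_K|$, so the $O(X^{1-c})$ omitted fields do not affect the average. By \eqref{eq:sigma} and \eqref{eq:trunc}, $\avg_\Sigma s\le\frac32+O_\Sigma(2^{-r}+\eps)$. Now let $r\to\infty$ and $\eps\to0$.
\end{proof}

\section{The average rank is bounded over cubic fields}\label{sec:ranks}

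\begin{proof}[Proof of Theorem $\ref{thm:abvar}$]
Each composition factor $M$ of $A[2]$ is either $\F_2$ or $V_L$, for some cubic field $L$. In the second case, $M=E[2]$ for an elliptic curve $E$ with $E(\Q)[2]=0$. Let $S$ contain $2$, $\infty$, and the bad primes of $A$ and of these curves. Let $G_{K,S}$ be the Galois group of the maximal extension of $K$ unramified outside $S$. Then
\[\rk A(K)\le\dim H^1(G_{K,S},A[2])\le\sum_M\dim H^1(G_{K,S},M).\]
If $M=\F_2$, then the summand is at most $\dim\Cl(K)[2]+O(1)$, and $\#\Cl(K)[2]$ has bounded average over cubic fields by \cite{quartic}. If $M=E[2]$, then the summand is at most $\dim\Sel_2(E/K)+O(1)$. This has bounded average by \eqref{eq:split} and Theorem \ref{thm:selmer}(2).
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:rank}$]
Part (1) is a case of Theorem \ref{thm:abvar}. Part (2) follows from Theorem \ref{thm:selmer}(2), since $\rk A_K(\Q)\le\dim\Sel_2(A_K)$.
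\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:stable}$]
The $2$-parity conjecture is known for all elliptic curves over totally real fields: the $2^\infty$-Selmer corank is even if and only if the root number is $1$. The last cases are due to Green and Maistret \cite{GM}, following work of Monsky, T.\ and V.\ Dokchitser, and Nekov\'a\v r. If $K\not\simeq L$, then $E(K)[2]=0$, and the Cassels--Tate pairing shows that this corank has the same parity as $\dim\Sel_2(E/K)$. The same holds over $\Q$. So $s=\dim\Sel_2(A_K)$ satisfies $(-1)^s=w(K)$.

If $w(K)=1$, let $u$ be the proportion of $K\in\Sigma$ with $s=0$. Then \eqref{eq:trunc} gives $u+4(1-u)\le3$, so $u\ge\frac13$. These fields have $\rk E(K)=\rk E(\Q)$. By \cite[\S3]{LOT}, only finitely many non-Galois cubic fields have $\rk E(K)=\rk E(\Q)$ and $E(K)\ne E(\Q)$. This proves (1).

If $w(K)=-1$, let $u$ be the proportion with $s=1$. Then $2u+8(1-u)\le3$, so $u\ge\frac56$. For these fields, the growth in the corank is odd and at most $1$. This proves (2).

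Finally, consider the family of totally real cubic fields in which every bad prime of $E$ splits completely. In this family, $w(E/K)=w(E/\Q)^3$, so $w(K)=1$. The first assertion of the theorem therefore follows from (1).
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:eleven}$]
The curve $E=X_1(11)$ has conductor $11$, split multiplicative reduction at $11$, and root number $1$. Its five rational points are cusps. For totally real $K$, we have $w(K)=1$ exactly when $K$ has an odd number of primes above $11$, that is, when $11$ is totally split, inert, or totally ramified. By \cite[Thm.\ 8]{BST}, this happens for a proportion
\[\frac{\frac16+\frac13+11^{-2}}{1+11^{-1}+11^{-2}}=\frac{123}{266}\]
of totally real cubic fields. By Theorem \ref{thm:stable}, $E(K)$ consists of cusps for a proportion of at least $\frac{41}{266}>0.15$.
\end{proof}

\end{document}
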